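\documentclass[11pt]{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{obstacle}{Obstacle}
\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newenvironment{proofclaim}{\noindent\emph{Proof.} }{\hfill$\diamond$\par\medskip}

\newcommand{\X}{\mathcal{X}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\LOG}{\mathsf{L}}
\newcommand{\KLP}{$k$-\textsc{Leaf Power}}
\newcommand{\KSP}{$k$-\textsc{Steiner Power}}

\title{Logarithmic-space Recognition of $k$-Steiner Powers, for Every $k$}
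\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is a \emph{$k$-Steiner power} if its vertices can be placed on distinct nodes of a tree so that two of them are adjacent exactly when their distance is at most $k$. It is a \emph{$k$-leaf power} if this can be done using leaves only. Ducoffe (\emph{WG'19}) recognized $4$-Steiner powers and $6$-leaf powers in polynomial time, and Lafond (\emph{SODA'22}) recognized $k$-leaf powers in time $n^{f(k)}$.
We prove that, for every $k$, both classes can be recognized, and a tree constructed, in deterministic logarithmic space. This determines their complexity exactly: recognition is $\LOG$-complete for every fixed $k\ge1$ in the Steiner case, and for every fixed $k\ge3$ in the leaf case.
We give two algorithms that are uniform in $k$. They use space $f(k)+O(\log n)$ and $O(k^7\log n)$, respectively. The first one places both problems in para-$\LOG$, a subclass of $\mathsf{FPT}$. Our main tool is a chordal completion of the Hasse diagram of the clique-intersections, whose clique number is bounded in terms of $k$ and which can be computed without knowing any root.
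\end{abstract}

\section{Introduction}\label{sec:intro}

Phylogenetic reconstruction asks for an evolutionary tree that agrees with measured similarities between species. In the coarsest model, the measurements only say which pairs of species are close, and so they form a graph $G=(V,E)$. One then looks for a tree $T$ containing $V$ in which two species are at distance at most $k$ if and only if they are adjacent in $G$. If the species have to be leaves, then $T$ is a \emph{$k$-leaf root} and $G$ is a \emph{$k$-leaf power}~\cite{NRT02}. If they may also be internal nodes, then one speaks of a \emph{$k$-Steiner root} and a \emph{$k$-Steiner power}~\cite{LKJ00}.

For a long time, the recognition of $k$-leaf powers advanced by one value of $k$ at a time~\cite{NRT02,BL06,BLS08,CK07}, up to Ducoffe's algorithm for $k=6$~\cite{Duc19}. Eppstein and Havvaei proved fixed-parameter tractability in $k$ plus the degeneracy~\cite{EH20}. Lafond then gave an algorithm for all $k$, with running time $n^{f(k)}$ for a tower function $f$~\cite{Laf23}. When $k$ is part of the input the problem is $\mathsf{NP}$-complete~\cite{DLN26}, although it remains tractable on some special classes~\cite{CR26}. We lower the upper bound from polynomial time to logarithmic space. Here and below, $n=|V|$ and the constants hidden by $O(\cdot)$ are absolute.

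\begin{maintheorem}\label{thm:leaf}
Given a graph $G$ and an integer $k\ge3$, one can decide deterministically whether $G$ is a $k$-leaf power, and if so output a $k$-leaf root, within either of the following space bounds:
\begin{enumerate}[label=(\roman*),nosep]
\item $f(k)+O(\log n)$, where $f(k)=2^{2^{2^{O(k^2)}}}$;
\item $O(k^7\log n)$.
\end{enumerate}
For every fixed $k\ge3$, the decision problem is $\LOG$-complete.
\end{maintheorem}

In bound~(i), the coefficient of $\log n$ does not depend on $k$. The problem is therefore in the class para-$\LOG$ (see~\cite{EST15}). Counting configurations shows that the same algorithm runs in time $2^{O(f(k))}n^{O(1)}$. Thus fixed-parameter tractability, which is asked about in~\cite{Laf23,DLN26}, is one consequence of~(i). Bound~(ii) is polynomial in $k$, so the space stays polylogarithmic when $k$ is polylogarithmic in $n$. For fixed $k$, either bound puts the problem in $\mathsf{NC}^2$.

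Less has been published on Steiner powers. Polynomial-time algorithms were given for $k\le2$ by Lin, Kearney and Jiang~\cite{LKJ00}, for $k=3$ by Chang and Ko~\cite{CK07}, and for $k=4$ by Ducoffe, as the main theorem of~\cite{Duc19}. A graph without true twins is a $k$-Steiner power if and only if it is a $(k+2)$-leaf power, so Lafond's algorithm applies to such graphs. However, twins cannot simply be discarded, because they must occupy distinct nodes. For instance, a triangle is not a $1$-Steiner power. Our main result covers all graphs and all values of $k$.

\begin{maintheorem}\label{thm:steiner}
Given a graph $G$ and an integer $k\ge1$, one can decide deterministically whether $G$ is a $k$-Steiner power, and if so output a $k$-Steiner root, within either of the space bounds {\rm(i)} and {\rm(ii)}. For every fixed $k\ge1$, the decision problem is $\LOG$-complete.
\end{maintheorem}

The upper bounds of Theorem~\ref{thm:leaf} reduce to those of Theorem~\ref{thm:steiner}, and the lower bounds are easy (Section~\ref{sec:problems}). Our work therefore lies in the two algorithms for Steiner powers.

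\subsection{The difficulties of working in small space}\label{sec:difficulties}

Like~\cite{CK07,Duc19}, we use dynamic programming. In those papers a partial solution is a tree, and the part of it that spans a single separator may have linear size. We cannot store even one such object.

\begin{obstacle}\label{obs:root}
Describe a root by an amount of information per vertex that depends on $k$ only.
\end{obstacle}

Next, we need a decomposition on which to run the dynamic program. The $k$-Steiner powers have bounded clique-width~\cite{GW09} but unbounded treewidth, so the logarithmic-space algorithms of Elberfeld, Jakoby and Tantau~\cite{EJT10} do not apply to them directly. We pass to an auxiliary graph of treewidth $O(k)$. This is not yet enough for bound~(i), because listing the elements of a single bag may take $\Theta(k\log n)$ bits.

\begin{obstacle}\label{obs:dec}
Compute a decomposition while storing only a constant number of pointers to the input.
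\end{obstacle}

Finally, the usual space-efficient evaluation of a dynamic program on a tree keeps one table at each of $\log n$ levels. Once more, this multiplies $\log n$ by a function of $k$.

\begin{obstacle}\label{obs:dp}
Evaluate the dynamic program with a constant number of bits per level of recursion.
\end{obstacle}

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes the terminology and lists the steps of the algorithm.

The next two sections are structural. Ducoffe showed that a clique-intersection spans a subtree of the root that cannot absorb another vertex of $G$ without its diameter growing~\cite[Section~3]{Duc19}. In Section~\ref{sec:structure} we start from this fact, and we deduce that every node of a root yields a short chain that separates the Hasse diagram of the clique-intersections. In Section~\ref{sec:colour} we remove Obstacle~\ref{obs:root}, by showing that the depths of the vertices modulo $3k+1$ suffice to rebuild a root. Residues of depths were already used by Eppstein and Havvaei~\cite{EH20}, together with a set of edges in a graph product. We do without this set of edges by using a single-linkage construction, in the spirit of the ultrametric sandwich algorithm of~\cite{FKW95}.

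Sections~\ref{sec:dec} to~\ref{sec:dp} follow the steps of the algorithm. Section~\ref{sec:dec} removes Obstacle~\ref{obs:dec} by means of separators with many full components, which we call hubs. That a node of large degree in a root leaves many similar parts in the graph is also the starting point of~\cite{Laf23}. Sections~\ref{sec:layout} and~\ref{sec:summary} set up the dynamic program. Section~\ref{sec:dp} removes Obstacle~\ref{obs:dp} with the register technique of Ben-Or and Cleve~\cite{BC92}, in the form given to it by Cook and Mertz~\cite{CM20}. Open questions are collected in Section~\ref{sec:ccl}.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite, simple and nonempty, and they need not be connected. We write $N[v]$ for the closed neighbourhood of a vertex $v$, and $N(D)$ for the set of vertices outside $D$ with a neighbour in $D$. Two vertices are \emph{true twins} if they have the same closed neighbourhood. A component $D$ of $F-S$ is \emph{full} if $N(D)=S$. Throughout the paper,
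\[ s:=k+1 \qquad\text{and}\qquad M:=3k+1. \]

Our algorithms have a read-only input and a write-only output, and only their work space is counted. A constant number of them can be composed by recomputing intermediate bits on demand. All our intermediate outputs have length $(nk)^{O(1)}$, so the space bounds add up, with an overhead of $O(\log(nk))$.

\subsection{Problems considered}\label{sec:problems}

A \emph{$k$-Steiner root} of $G=(V,E)$ is a tree $T$ with $V\subseteq V(T)$ such that, for distinct $u,v\in V$, we have $uv\in E$ if and only if $\dist_T(u,v)\le k$. The nodes outside $V$ are \emph{Steiner nodes}. If all members of $V$ are leaves, then $T$ is a \emph{$k$-leaf root}. (Steiner leaves can be pruned in logarithmic space, if desired.)

\begin{center}
\fbox{\begin{minipage}{.93\linewidth}
\begin{problem}[\KSP, resp.\ \KLP]\
\begin{description}[nosep]
\item[Input:] A graph $G$ and an integer $k$.
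\item[Output:] A $k$-Steiner root, resp.\ a $k$-leaf root, of $G$, or the answer that none exists.
\end{description}
\end{problem}
\end{minipage}}
\end{center}

A $k$-Steiner power is the intersection graph of balls of radius $k$ in the tree obtained by subdividing every edge of a root once. In particular, it is chordal.

\begin{lemma}[\cite{BLS08}]\label{lem:twins}
Let $k\ge3$, and let $G'$ be obtained from $G$ by keeping one vertex from every class of true twins. Then $G$ is a $k$-leaf power if and only if $G'$ is a $(k-2)$-Steiner power.
\end{lemma}

To turn a $(k-2)$-Steiner root of $G'$ into a $k$-leaf root of $G$, replace every vertex by a Steiner node and attach its twin class to that node as leaves. Both this and the construction of $G'$ take logarithmic space.

\begin{lemma}\label{lem:hard}
Deciding \KSP\ for a fixed $k\ge1$, or \KLP\ for a fixed $k\ge3$, is $\LOG$-hard under $\mathsf{NC}^1$ reductions.
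\end{lemma}

\begin{proof}
Deciding whether an undirected graph $F$ is acyclic is $\LOG$-complete under these reductions~\cite{CM87}. Let $G$ have the vertices of $F$ and one more vertex for each pair $\{x,y\}$ of them. The vertex $\{x,y\}$ is adjacent to $x$ and $y$ if $xy\in E(F)$, and there are no other edges. If $F$ has a cycle, then $G$ is bipartite and has a cycle, so it is not chordal.

Otherwise $G$ is a forest. Replace each of its edges by a path of length $k$, and join each component to a common new node by a path of length $k+1$. This gives a $k$-Steiner root. Doing so for $k-2$ and moving every vertex to a new pendant leaf gives a $k$-leaf root.
\end{proof}

\subsection{Algorithmic tool-kit: Chordal graphs in logarithmic space}

By Reingold's theorem~\cite{Rei08}, connectivity in undirected graphs is decidable in logarithmic space. This also gives maximum-weight spanning forests: order the edges by nonincreasing weight, and keep those whose ends are not connected by earlier edges.

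A \emph{tree decomposition} of a graph $F$ is a tree with a set of vertices of $F$, called a \emph{bag}, at each node. Every edge must lie in a bag, and the bags containing any given vertex must form a nonempty subtree. A \emph{clique-tree} is a tree decomposition whose bags are the maximal cliques. A graph is chordal if and only if it has a clique-tree, if and only if it is an intersection graph of subtrees of a tree. In that case, every maximum-weight spanning tree on the maximal cliques, for the weights $|K\cap K'|$, is a clique-tree~\cite{BP93}.

For a set $A$ of vertices we put
\[ A^*:=\bigcap_{a\in A}N[a] \qquad\text{and}\qquad \cl(A):=A^{**}. \]
The map $\cl$ is a closure operator. If $A$ is a clique, then $A^*$ is the union, and $\cl(A)$ is the intersection, of the maximal cliques that contain $A$.

\begin{lemma}\label{lem:cliquetree}
In logarithmic space, we can test whether a graph $F$ is chordal and, if so, output a clique-tree.
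\end{lemma}

\begin{proof}
The graph $F$ is not chordal if and only if it has an induced path $xvy$ whose ends are connected in $F-(N[v]\setminus\{x,y\})$. So suppose that $F$ is chordal and not complete. It suffices to list its maximal cliques. For nonadjacent $y\ne z$, let $D$ be the component of $z$ in $F-N[y]$, and let $K(y,z):=(N(D)\cup\{y\})^*$. We show that every maximal clique $K$ has this form. We can then discard the duplicates and the sets that are not maximal cliques.

In some clique-tree, let $K'$ be a neighbour of $K$ for which $S:=K\cap K'$ is largest. Choose $y\in K\setminus S$ and $z\in K'\setminus S$. The set $S$ separates $y$ from $z$ and is adjacent to both, so $N(D)=S$. If another maximal clique contained $S\cup\{y\}$, then so would a neighbour of $K$ in the clique-tree, contrary to the choice of $K'$. Hence $K=K(y,z)$.
\end{proof}

\paragraph{The cover graph.}
For the input graph $G=(V,E)$, let
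\[ \X:=\{\cl(\{u,v\}) \mid u=v\in V \text{ or } uv\in E\}. \]
The \emph{cover graph} $H$ has vertex set $\X$. It has an edge $XY$ whenever $X\subsetneq Y$ and no member of $\X$ lies strictly between the two. We have $|\X|\le n^2$, and $H$ can be computed in space $O(\log n)$. We will see that in a Steiner power, $\X$ consists of all the nonempty intersections of maximal cliques. Thus $H$ is the Hasse diagram of the clique arrangement used in~\cite{NRT02,NR16,Duc19}. A \emph{chain} is a subset of $\X$ that is totally ordered by inclusion.

\subsection{Highlights of the algorithm}\label{sec:highlights}

The algorithms for bounds (i) and (ii) differ only in how they carry out Steps S.1 and S.4.

\begin{enumerate}[label=\textbf{S.\arabic*},start=0]
\item (\emph{Initialization.}) Reject if $G$ is not chordal. Compute the cover graph $H$.
\item (\emph{Decomposition.}) Compute a tree decomposition of $H$ whose bags have size at most $w=w(k)$, or reject (Theorem~\ref{thm:dec}).
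\item (\emph{Layout.}) Arrange $V$ on the leaves of a binary tree. Reject unless, for every node, the vertices below it have at most $4w^2$ different neighbourhoods among the remaining vertices (Theorem~\ref{thm:layout}).
\item (\emph{Summaries.}) Define an automaton on this tree whose runs describe the valid colourings of $G$, a notion introduced in Section~\ref{sec:colour} (Theorem~\ref{thm:summary}).
\item (\emph{Dynamic programming.}) Find a run, and hence a valid colouring, or reject (Theorem~\ref{thm:dp}).
\item (\emph{Output.}) Turn the colouring into a $k$-Steiner root (Theorem~\ref{thm:colour}).
\end{enumerate}

\section{Locating the clique-intersections in a root}\label{sec:structure}

In this section, $G$ is a $k$-Steiner power. We fix a root and subdivide each of its edges once. Call the resulting tree $\hT$, and let $d$ be its distance function. Then $d(u,v)$ is even for all $u,v\in V$, and $u\in N[v]$ if and only if $d(u,v)\le2k$. For a node $p$ of $\hT$ and an integer $r$, we define the \emph{ball}
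\[ B(p,r):=\{v\in V\mid d(p,v)\le r\}. \]
It is a clique if $r\le k$. The tree $\hT$ is used in the analysis only.

\subsection{A general fact on trees}

For every nonempty $A\subseteq V$, fix two vertices $u,v\in A$ at maximum distance (equal if $|A|=1$). The \emph{centre} $c(A)$ is the middle node of the $uv$-path, and $r(A):=d(u,v)/2$.

\begin{lemma}[folklore]\label{lem:far}
For every node $p$ of $\hT$,
\[ \max_{a\in A}d(p,a)=\max\{d(p,u),d(p,v)\}=d(p,c(A))+r(A). \]
\end{lemma}

\begin{proof}
The path from $p$ to at least one of $u,v$ goes through $c(A)$, which gives the second equality. Applied to $p=a\in A$, it gives $d(a,c(A))\le r(A)$. The first equality now follows from the triangle inequality.
\end{proof}

\subsection{A structure theorem}

Property~\ref{P2} below restates a part of Ducoffe's structure theorem~\cite[Section~3]{Duc19} in terms of balls. Our decomposition rests on Properties~\ref{P3} and~\ref{P4}.

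\begin{theorem}\label{thm:structure}
The following properties hold.
\begin{enumerate}[label=\rm(P\arabic*),ref=(P\arabic*)]
\item\label{P1} For every nonempty clique $A$, we have $A^*=B(c(A),2k-r(A))$ and $\cl(A)\in\X$.
\item\label{P2} Every $X\in\X$ satisfies $X=B(c(X),r(X))$ and $r(X)\le k$. If $X\subseteq Y\in\X$, then $d(c(X),c(Y))+r(X)\le r(Y)$.
\item\label{P3} For every node $p$ of $\hT$, there is a chain $\beta(p)$ of size at most $s$ that contains all the members of $\X$ with centre $p$, and such that the centres of the members of any one component of $H-\beta(p)$ lie in a single component of $\hT-p$.
\item\label{P4} For every $Z\in\X$, a path of $H$ contains at most $\ell:=(s+1)^s$ subsets of $Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
(\emph{Property~\ref{P1}.}) By Lemma~\ref{lem:far}, $A^*=\{u,v\}^*=B(c(A),2k-r(A))$, where $u,v$ is the farthest pair of $A$. Hence $\cl(A)=\cl(\{u,v\})\in\X$.

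(\emph{Property~\ref{P2}.}) As $X$ is a clique, $r(X)\le k$. Lemma~\ref{lem:far} gives $X\subseteq B(c(X),r(X))$. By~\ref{P1}, every vertex of this ball is within distance $2k$ of all of $X^*$, so it belongs to $X^{**}=X$. If $X\subseteq Y$, then
\[ d(c(Y),c(X))+r(X)=\max_{x\in X}d(c(Y),x)\le r(Y). \]

(\emph{Property~\ref{P3}.}) Put
\[ \beta(p):=\{\cl(B(p,r))\mid 0\le r\le k,\ B(p,r)\ne\emptyset\}. \]
By~\ref{P1}, this is a chain of size at most $s$. By~\ref{P2}, it contains every member of $\X$ with centre $p$.

Let $X\subsetneq Y$ be adjacent in $H$, and suppose that $p$ lies on the path from $c(X)$ to $c(Y)$. Let $r:=d(p,c(X))+r(X)$, so that $X\subseteq B(p,r)$. By~\ref{P2},
\[ d(c(Y),p)+r=d(c(Y),c(X))+r(X)\le r(Y), \]
so $r\le k$ and $B(p,r)\subseteq Y$. Therefore $X\subseteq\cl(B(p,r))\subseteq Y$. No member of $\X$ lies strictly between $X$ and $Y$, so one of the two belongs to $\beta(p)$. Consequently, the ends of any edge of $H-\beta(p)$ have their centres in the same component of $\hT-p$.

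(\emph{Property~\ref{P4}.}) Root $\hT$ at $c(Z)$. We prove the following by downward induction on $j\le s$: if all the centres of a path of $H$ lie in the subtree of a node $p$ of depth $j$, then the path contains at most $(s+1)^{s-j}-1$ subsets of $Z$.

For $j=s$, this holds because the subsets of $Z$ have their centres at depth at most $k$, by~\ref{P2}. For $j<s$, delete $\beta(p)$ from the path. This removes at most $s$ members and leaves at most $s+1$ subpaths. By~\ref{P3}, each subpath has all its centres in the subtree of one child of $p$. The total is therefore at most
\[ s+(s+1)\big((s+1)^{s-j-1}-1\big)=(s+1)^{s-j}-1. \]
The case $j=0$ proves the property.
\end{proof}

\section{Steiner roots as colourings}\label{sec:colour}

A \emph{colouring} is any map $\gamma:V\to\Z_M$. It is meant to record the heights of the vertices in a rooted Steiner root. For $\rho\in\Z_M$, let $\delta_\rho(v)\in\{0,\dots,M-1\}$ be the residue of $\rho-\gamma(v)$. Informally, this is how far $v$ lies below level $\rho$.

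\begin{definition}\label{def:valid}
Let $u\ne v$ satisfy $\delta_\rho(u),\delta_\rho(v)\le2k$, and let $\delta:=\delta_\rho(u)+\delta_\rho(v)$. The pair $uv$ is
\begin{itemize}[nosep]
\item a \emph{$\rho$-link} if $uv\in E$ and $\delta\ge k-1$;
\item a \emph{$\rho$-conflict} if $\delta=0$, or if $uv\notin E$ and $\delta\le k$.
\end{itemize}
The colouring $\gamma$ is \emph{valid} if it satisfies the following two conditions.
\begin{enumerate}[label=(V\arabic*),nosep]
\item\label{V1} For every $uv\in E$, the difference $\gamma(u)-\gamma(v)$ is congruent to an integer in $[-k,k]$.
\item\label{V2} For every $\rho$, no path of $\rho$-links joins the two ends of a $\rho$-conflict.
\end{enumerate}
\end{definition}

The two ends of a link are forced to have the same ancestor at level $\rho$, whereas the two ends of a conflict must have different ones. It turns out that nothing else is required.

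\begin{theorem}\label{thm:colour}
A graph is a $k$-Steiner power if and only if it is chordal and has a valid colouring. Given a valid colouring of a chordal graph, we can output a $k$-Steiner root in space $O(\log(nk))$.
\end{theorem}

\begin{proof}
\textbf{From a root to a colouring.}
Let $T$ be a $k$-Steiner root of $G$. We already know that $G$ is chordal. Attach a pendant path of $2k$ Steiner nodes to $T$, and root the tree at the end of this path. Let the \emph{height} $h(x)$ of a node be minus its depth, and let $\gamma:=h\bmod M$ on $V$. Condition~\ref{V1} is clear.

Let $u=x_0,\dots,x_m=v$ be a path of $\rho$-links with $u\ne v$. The integers $h(x_i)+\delta_\rho(x_i)$ are all congruent to $\rho$, and consecutive ones differ by at most $k+2k<M$. So they have a common value $\tau$. Let $a_i$ be the ancestor of $x_i$ at height $\tau$. If $a_i\ne a_{i+1}$, then
\[ \dist_T(x_i,x_{i+1})\ge\delta_\rho(x_i)+\delta_\rho(x_{i+1})+2\ge k+1, \]
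which is impossible for an edge of $G$. Hence $a_0=a_m$, and so $0<\dist_T(u,v)\le\delta_\rho(u)+\delta_\rho(v)$. It follows that $uv$ is not a $\rho$-conflict, which proves~\ref{V2}.

\medskip\noindent
\textbf{From a colouring to a root.}
Let $G$ be chordal and let $\gamma$ be valid. For an edge traversed from $u$ to $v$, let $\Delta(u,v)$ be the representative of $\gamma(v)-\gamma(u)$ in $[-k,k]$. The sum of $\Delta$ around a triangle is a multiple of $M$ of absolute value at most $3k$, so it is zero. Every longer cycle splits along a chord, so by induction the sum around every cycle is zero. Hence there is a map $h:V\to\Z$ with $h\equiv\gamma\pmod M$ and $|h(u)-h(v)|\le k$ for all $uv\in E$.

For $\tau\in\Z$, let $G_\tau$ be the graph whose vertices are the $v\in V$ with $h(v)\le\tau$, and whose edges are the $uv\in E$ with
\[ h(u)+h(v)+k\le2\tau+1. \]
Both ends of such an edge do have height at most $\tau$, because $2h(u)\le h(u)+h(v)+k$. Clearly $G_\tau\subseteq G_{\tau+1}$. The \emph{window} of $\tau$ is the set of vertices $v$ with $\tau-2k\le h(v)\le\tau$. On the window we have $\delta_\tau=\tau-h$, and the edges of $G_\tau$ are exactly the $\tau$-links.

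\begin{claim}\label{cl:window}
If two vertices of the window of $\tau$ are connected in $G_\tau$, then they are joined by a path of $\tau$-links.
\end{claim}

\begin{proofclaim}
Take a shortest path between them in $G_\tau$, and let $y$ be a lowest vertex on it. Suppose that $h(y)<\tau-2k$. Then $y$ is an internal vertex, and its neighbours $x,z$ on the path have heights in $[h(y),h(y)+k]$. Let
\[ \tau':=\lfloor(h(x)+h(z)+k)/2\rfloor\le h(y)+2k<\tau. \]
If $xz\in E$, then $xz$ is an edge of $G_{\tau'}\subseteq G_\tau$, and the path was not shortest. So $xz\notin E$. As $h(y)\le h(x),h(z)$, both $xy$ and $yz$ are edges of $G_{\tau'}$. As $h(y)\ge\tau'-2k$, the vertices $x,y,z$ are in the window of $\tau'$, so these two edges are $\tau'$-links. But $2\tau'-h(x)-h(z)\le k$, so $xz$ is a $\tau'$-conflict. This contradicts~\ref{V2}. Thus the path stays in the window.
\end{proofclaim}

Let $\tau_0:=\min h$ and $\tau_1:=\max h+k$, so that $G_{\tau_1}=G$. We define a tree $T$ with a node $(\tau,C)$ for every $\tau\in[\tau_0,\tau_1]$ and every component $C$ of $G_\tau$. For $\tau<\tau_1$, the parent of $(\tau,C)$ is the node $(\tau+1,C')$ with $C\subseteq C'$. One extra node is the parent of all the nodes $(\tau_1,C)$. We place each vertex $v$ at the node $(h(v),C)$ with $v\in C$.

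Vertices in different components of $G$ are at distance at least $2k+2$ in $T$. Let $u\ne v$ be in the same component, and let $\lambda$ be the least integer such that they are connected in $G_\lambda$. Their distance in $T$ is $2\lambda-h(u)-h(v)$. If $uv\in E$, then $\lambda\le\lfloor(h(u)+h(v)+k)/2\rfloor$, so the distance is at most $k$.

Conversely, suppose that the distance is at most $k$. Then $u$ and $v$ are in the window of $\lambda$, and their distance equals $\delta_\lambda(u)+\delta_\lambda(v)$. By Claim~\ref{cl:window} and~\ref{V2}, the pair $uv$ is not a $\lambda$-conflict. Hence the distance is positive and $uv\in E$. So the vertices occupy distinct nodes, and $T$ is a $k$-Steiner root.

Finally, we compute $h(v)$ by starting from the colour of the least vertex in the component of $v$, and summing $\Delta$ along the path to $v$ in a spanning forest. These values are in $O(nk)$. A node $(\tau,C)$ is named by $\tau$ and the least vertex of $C$. Thus $T$ can be output in space $O(\log(nk))$.
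\end{proof}

\section{Step S.1: Decomposing the cover graph}\label{sec:dec}

\begin{theorem}\label{thm:dec}
Given $G$ and $k$, we can either output a tree decomposition of $H$ with bags of size at most $w$, or correctly report that $G$ is not a $k$-Steiner power,
\begin{enumerate}[label=(\roman*),nosep]
\item in space $O(k^3+\log n)$, with $w=s(s2^s+s+1)^k=2^{O(k^2)}$;
\item in space $O(k\log n)$, with $w=3s+1$.
\end{enumerate}
\end{theorem}

We number the members of $\X$ from $1$ to $|\X|$, and in this section neighbourhoods are taken in $H$. We start with part~(ii), which is the easier one.

\subsection{A decomposition with small bags}

We use the recursion of Robertson and Seymour~\cite{RS95}. As in~\cite{EJT10}, a subproblem is described by its boundary and one of its elements.

\begin{proof}[Proof of Theorem~\ref{thm:dec}(ii)]
A \emph{block} is a connected set $D\subseteq\X$ with $|N(D)|\le2s$. It is described by $N(D)$ and its least member $X_D$. The root of our decomposition has an empty bag, and its children are the components of $H$, which are blocks.

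For a block $D$, let $W:=N(D)\cup\{X_D\}$. By exhaustive search, we find the first set $S\subseteq\X$ of size at most $s$ such that every component of $H-S$ contains at most $s$ members of $W$. If there is none, then we reject. This is correct for the following reason. If $G$ is a $k$-Steiner power, then $\hT$ has a node $p$ such that each component of $\hT-p$ contains the centres of at most $\lfloor|W|/2\rfloor\le s$ members of $W$. By~\ref{P3}, the set $\beta(p)$ is then a possible choice.

The bag of $D$ is $U:=W\cup(S\cap D)$, of size at most $3s+1$. The children of $D$ are the components $D'$ of $H[D\setminus U]$. Such a $D'$ lies in a component $C$ of $H-S$, and $N(D')\subseteq U$. Hence $N(D')\subseteq S\cup(W\cap C)$, so $D'$ is a block. By induction on $|D|$, the bags of $D$ and of its descendants form a tree decomposition of $H[D\cup N(D)]$.

We name each block $D$ of the recursion by $X_D$. These names are distinct, because $X_D$ lies in no child of $D$. To produce the output, we take each $X\in\X$ in turn and descend from the root. We always move to the child that contains $X$, until $X$ is in the bag of the current block $D$. If $X=X_D$, then we output this bag and the name of the parent. Only the current block and its parent are stored, which takes space $O(k\log n)$.
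\end{proof}

\subsection{Hubs}

For part~(i) we cannot afford to store an arbitrary bag. We restrict ourselves to separators that have short names and that never cross each other.

\begin{definition}
A \emph{hub} is a nonempty chain $S$ of size at most $s$ such that $H-S$ has at least $s+1$ full components. It \emph{separates} $X$ from $Y$ if they lie in different components of $H-S$.
\end{definition}

We name hubs by hashing, as in colour coding and random separation~\cite{AYZ95,CCC06}. Property~\ref{P4} is what makes this possible: the paths that witness a hub may be long, but the hash function only has to be correct on boundedly many of their members.

\begin{lemma}\label{lem:hubs}
In space $O(k^3+\log n)$ we can run through a family of hubs, with a membership test for the current hub. If $G$ is a $k$-Steiner power, then this family contains every hub.
\end{lemma}

\begin{proof}
Let $P:=2s^2\ell\lceil\log_2|\X|\rceil+2$, where $\ell=(s+1)^s$. A \emph{code} consists of three members $X,Y,Z$ of $\X$, a positive integer $m\le P$, and a set $R$ of at most $s$ residues modulo $m$. Its length is
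\[ O(\log n+k\log P)=O(\log n+k^3+k\log\log n)=O(k^3+\log n), \]
where we used $k\log\log n\le k^2+(\log\log n)^2$.

Given a code, call a member of $\X$ \emph{red} if it is a subset of $Z$ and its number modulo $m$ is in $R$. We skip the code if $X$ or $Y$ is red. Otherwise, let $D_X$ and $D_Y$ be the components of $X$ and $Y$ after the red members are deleted from $H$. The code \emph{denotes} the set $N(D_X)\cap N(D_Y)$. With $O(\log n)$ more space, we can test membership in this set, and then test whether it is a hub. We run through all the codes and keep those that denote hubs.

Now let $G$ be a $k$-Steiner power and let $S$ be a hub. Let $Z$ be the largest set in the chain $S$, let $D_1\ne D_2$ be full components of $H-S$, and pick $X\in D_1$ and $Y\in D_2$. For each member of $S$, choose a path in $D_1$ from $X$ to one of its neighbours, and a path in $D_2$ from $Y$ to one of its neighbours. Let $Q$ consist of the subsets of $Z$ that occur on these paths. Then $Q\cap S=\emptyset$, and $|Q|\le2s\ell$ by~\ref{P4}.

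Let $\Pi$ be the product of the integers $|i-j|$, where $i$ ranges over the numbers of the members of $S$ and $j$ over those of $Q$. Then $1\le\Pi\le|\X|^{2s^2\ell}<2^{P-1}$. Since $\operatorname{lcm}(1,\dots,P)\ge2^{P-1}$ (see~\cite{Nai82}), some $m\le P$ does not divide $\Pi$. So $m$ divides none of the factors. Let $R$ be the set of residues of the members of $S$ modulo $m$.

For this code, all of $S$ is red and no chosen path has a red member. Therefore
\[ S\subseteq N(D_X)\subseteq D_1\cup S \qquad\text{and}\qquad S\subseteq N(D_Y)\subseteq D_2\cup S. \]
So the code denotes $S$.
\end{proof}

\subsection{The chordal completion}

Let $H^+$ be the graph on $\X$ in which distinct $X,Y$ are adjacent if
\begin{center}
$X\cup Y$ is a clique of $G$, and no hub separates $X$ from $Y$.
\end{center}
Clearly $H\subseteq H^+$. In a root, the first condition confines a clique of $H^+$ to a region of bounded radius, and the second one prevents it from spreading over many branches.

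\begin{lemma}\label{lem:completion}
If $G$ is a $k$-Steiner power, then $H^+$ is chordal and its cliques have size at most $s(s2^s+s+1)^k$.
\end{lemma}

\begin{proof}
We divide the proof into three claims. The first one is the usual argument for adding edges between highly connected vertices, as in~\cite{Bod96}.

\begin{claim}\label{cl:hubclique}
Every hub is a clique of $H^+$.
\end{claim}

\begin{proofclaim}
Two members of a hub are comparable, so their union is a clique of $G$. They are joined in $H$ by $s+1$ internally disjoint paths, through different full components. Hence no set of size at most $s$ separates them.
\end{proofclaim}

\begin{claim}
$H^+$ is chordal.
\end{claim}

\begin{proofclaim}
Assign to each $X\in\X$ the set of nodes $p$ of $\hT$ with $X\subseteq B(p,k)$. By Lemma~\ref{lem:far}, these are the nodes within distance $k-r(X)$ of $c(X)$, so they form a subtree. If the subtrees of $X$ and $Y$ meet, then $X\cup Y$ is a clique. Conversely, if $X\cup Y$ is a clique, then both subtrees contain $c(X\cup Y)$. Thus the first condition in the definition of $H^+$, taken alone, defines a chordal graph.

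Suppose that $H^+$ has an induced cycle of length at least four. By the above, two nonconsecutive members $X,Y$ of this cycle satisfy the first condition. So some hub $S$ separates them. By definition, no edge of $H^+$ joins two different components of $H-S$. Hence each of the two arcs of the cycle between $X$ and $Y$ has an internal member in $S$. By Claim~\ref{cl:hubclique}, these two members form a chord, a contradiction.
\end{proofclaim}

\begin{claim}
Every nonempty clique $\mathcal A$ of $H^+$ has size at most $s(s2^s+s+1)^k$.
\end{claim}

\begin{proofclaim}
The union of the members of $\mathcal A$ is a clique of $G$, and its closure $Z$ is in $\X$ by~\ref{P1}. All the members of $\mathcal A$ are subsets of $Z$. So they lie in one component of $H$, and by~\ref{P2} their centres are within distance $k$ of $c(Z)$.

Let $p$ be a node of $\hT$, and suppose that $\mathcal A$ meets more than $s2^s$ components of $H-\beta(p)$. Then $s+1$ of these have the same neighbourhood $S\subseteq\beta(p)$. They all lie in one component of $H$, so $S\ne\emptyset$, and they are full components of $H-S$. Thus $S$ is a hub that separates two members of $\mathcal A$, which is impossible. By~\ref{P3}, and since $|\beta(p)|\le s$, the centres of the members of $\mathcal A$ therefore meet at most $s2^s+s$ components of $\hT-p$.

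Consider the subtree of $\hT$ spanned by these centres and $c(Z)$, rooted at $c(Z)$. It has depth at most $k$, and every node has at most $s2^s+s$ children. So it has at most $(s2^s+s+1)^k$ nodes. By~\ref{P3}, each node is the centre of at most $s$ members of $\X$.
\end{proofclaim}

The last two claims prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dec}(i)]
We compute the graph defined like $H^+$, but with only the hubs that Lemma~\ref{lem:hubs} produces. This takes space $O(k^3+\log n)$. The resulting graph always contains $H$, and it equals $H^+$ if $G$ is a $k$-Steiner power. By Lemma~\ref{lem:completion}, we may reject if it is not chordal. Otherwise, Lemma~\ref{lem:cliquetree} gives a clique-tree, which is a tree decomposition of $H$. Again by Lemma~\ref{lem:completion}, we may reject if some bag has size more than $w$.
\end{proof}

\section{Step S.2: A layout with few neighbourhoods}\label{sec:layout}

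We now return from $H$ to $G$. A \emph{layout} is a rooted tree in which every internal node has exactly two children, together with an injection from $V$ to its leaves. For a node $t$, let $A_t$ be the set of vertices placed in the subtree of $t$. Two vertices of $A_t$ are in the same \emph{class} at $t$ if they have the same neighbours in $V\setminus A_t$.

\begin{theorem}\label{thm:layout}
From a tree decomposition of $H$ with bags of size at most $w$, we can compute a layout in logarithmic space. If $G$ is a $k$-Steiner power, then this layout has at most $4w^2$ classes at every node.
\end{theorem}

\begin{proof}
Root the decomposition. For each $v\in V$, attach a new leaf to the first node whose bag contains $\cl(\{v\})$, give it the same bag, and place $v$ there. Next, replace every node that has $j\ge1$ children by a downward path of $j+1$ copies of itself, and hang the $i$-th child from the $i$-th copy. The result is a layout, and it is still a tree decomposition of $H$.

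Let $t$ be a node with bag $S$, let $u\in A_t$, and let $v\in V\setminus A_t$. We claim that $uv\in E$ if and only if
\begin{equation}\label{eq:cut}
\text{some $X\in S$ satisfies\quad ($u\in X$ and $v\in X^*$)\quad or\quad ($u\in X^*$ and $v\in X$).}
\end{equation}
The condition is clearly sufficient. Conversely, let $uv\in E$ and $Z:=\cl(\{u,v\})$. There is a walk in $H$ that ascends from $\cl(\{u\})$ to $Z$ and then descends to $\cl(\{v\})$. Since $t$ is on the path between the leaves of $u$ and $v$, this walk contains some $X\in S$. The set $X$ contains $u$ or $v$. Moreover, $X$ is a subset of the clique $Z$, so $u,v\in X^*$. This proves~\eqref{eq:cut}.

Hence the class of $u$ is determined by which of the at most $2w$ sets $X$ and $X^*$, for $X\in S$, contain $u$. If $G$ is a $k$-Steiner power, then these sets are balls, by~\ref{P1} and~\ref{P2}. By Lemma~\ref{lem:far}, among any three vertices, a ball that contains the farthest pair also contains the third. So there are no three balls and three vertices such that each ball misses exactly one of the vertices, a different one each time. The membership patterns thus form a set system of VC-dimension at most two on at most $2w$ points. By the Sauer--Shelah lemma~\cite{Sau72}, there are at most $1+2w+\binom{2w}{2}\le4w^2$ patterns.
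\end{proof}

\section{Step S.3: Summarizing the partial solutions}\label{sec:summary}

Let $\Sigma:=\{0,1\}^b$. An \emph{automaton} with $b$-bit states on a layout consists of a set $R_t\subseteq\Sigma$ for every leaf $t$, and a relation $R_t\subseteq\Sigma^3$ for every internal node $t$. A \emph{run} gives each node $t$ a state $\sigma_t\in\Sigma$. We require $\sigma_t\in R_t$ at a leaf, and $(\sigma_t,\sigma_{t_1},\sigma_{t_2})\in R_t$ at a node with children $t_1,t_2$. The automaton is \emph{explicit} if membership in the $R_t$ can be decided in space $O(b+\log n)$.

\begin{theorem}\label{thm:summary}
On a layout with $n^{O(1)}$ nodes and at most $q$ classes at every node, there is an explicit automaton with $b=2M^3q^2$ that has a run if and only if $G$ has a valid colouring. A valid colouring can be read off from the states that any run gives to the leaves.
\end{theorem}

\begin{proof}
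Let $\gamma$ be a colouring of $G[A_t]$. For $\rho\in\Z_M$, let $\Gamma_\rho$ be the multigraph on $A_t$ with an edge of cost $0$ for every $\rho$-link and an edge of cost $1$ for every $\rho$-conflict. Condition~\ref{V2} says that no $\Gamma_\rho$ has a closed walk of total cost exactly $1$.

Number the classes at $t$ in the order of their least vertices. The \emph{type} of a vertex at $t$ is the pair formed by its class number and its colour. The \emph{summary} of $\gamma$ is the set of tuples $(\rho,i,a,a')$, with $i\in\{0,1\}$, such that $\Gamma_\rho$ has a walk of cost $i$ from a vertex of type $a$ to a vertex of type $a'$. Walks of length zero are allowed, so the summary tells which types occur. It fits in $2M(qM)^2=b$ bits.

\begin{claim}\label{cl:merge}
Let $t$ have children $t_1,t_2$, and let $\gamma_1,\gamma_2$ be valid colourings of $G[A_{t_1}],G[A_{t_2}]$. From their summaries, in space $O(b+\log n)$, we can decide whether $\gamma_1\cup\gamma_2$ is a valid colouring of $G[A_t]$, and compute its summary.
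\end{claim}

\begin{proofclaim}
Whether $u\in A_{t_1}$ and $v\in A_{t_2}$ are adjacent in $G$ depends only on their classes at $t_1$ and $t_2$. So~\ref{V1} can be checked on the types that occur. For the same reason, the edges of $\Gamma_\rho$ between $u$ and $v$ depend only on their types. Furthermore, the type of a vertex at $t_j$ determines its type at $t$. All this information is computable from $G$ and the layout in logarithmic space.

For each $\rho$, define a digraph with two nodes $(j,a,\mathrm{in})$ and $(j,a,\mathrm{out})$ for every $j\in\{1,2\}$ and every type $a$ that occurs at $t_j$. It has two kinds of arcs:
\begin{itemize}[nosep]
\item an \emph{inner} arc $(j,a,\mathrm{in})\to(j,a',\mathrm{out})$ of cost $i$, if $(\rho,i,a,a')$ is in the summary of $\gamma_j$;
\item a \emph{crossing} arc $(j,a,\mathrm{out})\to(3-j,a',\mathrm{in})$ of cost $i$, if the vertices of these two types are joined by edges of cost $i$.
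\end{itemize}
Cut a walk of $\Gamma_\rho$ at its edges between $A_{t_1}$ and $A_{t_2}$. This gives a walk of the digraph from an in-node to an out-node, with the same cost and the same end types. Conversely, given such a walk of the digraph, choose any witnessing walk for each inner arc. Consecutive witnesses are joined by an edge of the required cost, because these edges depend on the types only. In the same way, the closed walks of $\Gamma_\rho$ that visit both sides correspond to the nonempty closed walks of the digraph.

Since $\gamma_1$ and $\gamma_2$ are valid, a closed walk of cost $1$ must visit both sides. So both~\ref{V2} and the new summary reduce to reachability with cost $0$ or $1$ in digraphs with at most $4qM$ nodes. This is decided by marking nodes, with $O(qM)$ bits.
\end{proofclaim}

For a leaf $t$, let $R_t$ consist of the summaries of the colourings of $A_t$. These colourings are all valid, because $|A_t|\le1$. For an internal node, let $(\sigma,\sigma_1,\sigma_2)\in R_t$ if the procedure of Claim~\ref{cl:merge}, applied to $\sigma_1$ and $\sigma_2$, accepts and returns $\sigma$. Malformed strings are rejected.

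The restrictions of a valid colouring of $G$ are valid, and their summaries form a run. Conversely, in any run, the state at the leaf of $v$ determines a colour $\gamma(v)$. By Claim~\ref{cl:merge} and induction, the restriction of $\gamma$ to each $A_t$ is valid and has summary $\sigma_t$. At the root, this says that $\gamma$ is valid.
\end{proof}

\section{Step S.4: The dynamic programming in small space}\label{sec:dp}

This step combines two known techniques: the balancing of expression trees~\cite{Bre74}, and the evaluation of trees with a constant number of registers~\cite{BC92,CM20}. We give a full proof, because we need a run as the output and we need the exact form of the space bounds.

\begin{theorem}\label{thm:dp}
Given an explicit automaton with $b$-bit states on a layout with $n^{O(1)}$ nodes, we can output a run, or report that there is none,
\begin{enumerate}[label=(\roman*),nosep]
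\item in space $2^{2^{O(b)}}+O(\log n)$;
\item in space $O(b\log n)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $|t|$ be the number of nodes in the subtree of $t$. We use two kinds of \emph{pieces}.
\begin{itemize}
\item The \emph{subtree} $[t]$ has size $|t|$. Its \emph{value} is the set of states that $t$ takes in the runs on its subtree.
\item For a descendant $z$ of $t$, the \emph{context} $[t,z]$ consists of the nodes of the subtree of $t$ that are not in the subtree of $z$. It has size $|t|-|z|$. Consider the assignments of states to these nodes and to $z$ that satisfy the constraints of all the nodes of the context. The \emph{value} of the context is the set of pairs $(\sigma_t,\sigma_z)$ that occur in such assignments.
\end{itemize}

It is enough to test membership in the values of subtrees. Indeed, a run exists if and only if the value of the whole tree is nonempty. To find the state of a given node, we give the root the least state in that value, and we walk down towards the node. At each step we give the two children the least pair of states that lie in the values of their subtrees and satisfy the constraint of their parent. Only the current node and its state are stored, and the states found in this way form one run.

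\medskip\noindent
\textbf{Splitting the pieces.}
The values of a leaf and of an empty context are known directly. Any other piece, of size $m$ say, is split into three \emph{parts} at an internal node $c$ with children $c',c''$.
\begin{itemize}
\item For $[t]$, let $c$ be the deepest node in the subtree with $|c|>m/2$. The parts are $[t,c]$, $[c']$ and $[c'']$. They all have size at most $m/2$.
\item For $[t,z]$, let $c$ be the deepest node on the $tz$-path with $|c|-|z|>m/2$, and let $c'$ be its child on this path. The parts are $[t,c]$ and $[c',z]$, of size at most $m/2$, and the subtree $[c'']$, of size less than $m$.
\end{itemize}
The value of a piece is determined by $R_c$ and the values of its parts. The size is halved within every two splits, so the recursion has depth $O(\log n)$. The pieces on the recursion stack need not be stored. We only store which of the three parts was entered at each level, and we recompute the current piece from the initial one in space $O(\log n)$.

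\medskip\noindent
\textbf{Proof of (ii).}
To test whether a state, or a pair of states, is in the value of a piece, we try all the triples of $R_c$ and test the three parts recursively. Each level stores $O(b)$ bits.

\medskip\noindent
\textbf{Proof of (i).}
Let $\Lambda$ consist of all the subsets of $\Sigma$ and of $\Sigma^2$, so that $|\Lambda|=2^{2^{O(b)}}$. We use four global registers, each holding a vector of $\mathbb F_2^\Lambda$. Let $e_\lambda$ be the unit vector indexed by $\lambda\in\Lambda$. We define a procedure $\mathrm{Add}(P,i)$ that adds $e_{\val(P)}$ to register $i$, where $\val(P)$ is the value of the piece $P$. It must restore the other three registers, whatever they contain.

This is immediate if $P$ is a leaf or an empty context. Otherwise, let $P_1,P_2,P_3$ be the parts of $P$, and write $\val(P)=g(\val(P_1),\val(P_2),\val(P_3))$. The map $g:\Lambda^3\to\Lambda$, with any fixed value on arguments of the wrong kind, is computable in space $2^{O(b)}+O(\log n)$. Its trilinear extension is
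\[ \tilde g(x_1,x_2,x_3):=\sum_{\lambda_1,\lambda_2,\lambda_3\in\Lambda}x_1[\lambda_1]\,x_2[\lambda_2]\,x_3[\lambda_3]\;e_{g(\lambda_1,\lambda_2,\lambda_3)}. \]
Let $i_1,i_2,i_3$ be the registers other than $i$. For each of the eight vectors $\varepsilon\in\{0,1\}^3$, we do the following:
\begin{enumerate}[nosep]
\item call $\mathrm{Add}(P_j,i_j)$ for every $j$ with $\varepsilon_j=1$;
\item apply $\tilde g$ to the contents of registers $i_1,i_2,i_3$, and add the result to register $i$;
\item repeat the calls of the first line, which undoes them.
\end{enumerate}
Let $x_j$ be the initial content of register $i_j$, and let $y_j:=e_{\val(P_j)}$. By trilinearity over $\mathbb F_2$, the total added to register $i$ is
\[ \sum_{\varepsilon\in\{0,1\}^3}\tilde g(x_1+\varepsilon_1y_1,\,x_2+\varepsilon_2y_2,\,x_3+\varepsilon_3y_3)=\tilde g(y_1,y_2,y_3)=e_{\val(P)}. \]
So the procedure is correct. Each level of the recursion stores $O(1)$ bits. The second line makes no recursive call, so its work space is shared by all the levels. Starting from zero registers, we obtain the value of any subtree in space $2^{2^{O(b)}}+O(\log n)$.
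\end{proof}

We can now assemble the algorithm.

\begin{proof}[Proof of Theorems~\ref{thm:leaf} and~\ref{thm:steiner}]
We compose Steps S.0 to S.5 of Section~\ref{sec:highlights}, evaluating the relations of the automaton on demand. By Theorems~\ref{thm:dec} and~\ref{thm:layout}, no $k$-Steiner power is rejected in Steps S.0 to S.2. Any graph that passes these steps is chordal, and it comes with a layout that has $n^{O(1)}$ nodes and at most $q=4w^2$ classes at each node. By Theorems~\ref{thm:colour} and~\ref{thm:summary}, such a graph is a $k$-Steiner power if and only if the automaton has a run, and a run yields a root. The states have $b=32M^3w^4$ bits.

With part~(i) of Theorems~\ref{thm:dec} and~\ref{thm:dp}, we have $b=2^{O(k^2)}$, and the total space is $2^{2^{2^{O(k^2)}}}+O(\log n)$. With part~(ii) of both theorems, we have $b=O(k^7)$, and the total space is $O(k^7\log n)$. Lemma~\ref{lem:twins} transfers both bounds to leaf powers, and Lemma~\ref{lem:hard} gives $\LOG$-hardness.
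\end{proof}

\section{Conclusion}\label{sec:ccl}

Earlier algorithms for Steiner powers and leaf powers grew more involved with each new value of $k$. The structure of the classes does change: for $k\ge5$, the $k$-leaf powers have no finite set of forbidden induced subgraphs within the strongly chordal graphs~\cite{DLNV25}. Our results show that the complexity of recognition does not change. For every fixed $k$, recognizing $k$-Steiner powers is exactly as hard as recognizing forests.

We leave open whether our two bounds have a common strengthening, namely space $k^{O(1)}+O(\log n)$. Our function $f$ is triply exponential, and the running time of the first algorithm, although polynomial of a fixed degree, is far from practical. Finally, our roots are not chosen to be small. It would be interesting to know for which values of $k$ a root with the fewest Steiner nodes can be found in polynomial time.

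\end{document}
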